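\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fl}{(-\Delta)^{\alpha/2}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{mthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Uniqueness of positive solutions for Hamiltonian Schr\"odinger systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article, we prove that the Hamiltonian system $-\Delta u+u=v^p$, $-\Delta v+v=u^q$ in $\R^n$ has exactly one positive decaying solution up to translation, in every dimension and for all subcritical $p,q>0$ with $pq>1$, and that this solution is nondegenerate. The same holds for the fractional Laplacian if in addition $p,q\geq1$. A Hopf type lemma for anti-symmetric functions allows us to trap an arbitrary solution between two special ones, and a Pohozaev identity forces these two to coincide.
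\end{abstract}
\bigskip

\section{Introduction}

The classical theorem of Kwong \cite{Kw} says that $-\Delta u+u=u^p$ has at most one positive decaying solution in $\R^n$, up to translation. Together with the nondegeneracy of this solution, it underlies much of the theory of solitary waves and of concentration phenomena. In this paper, we prove both statements for the Hamiltonian system
\be
\left\{\begin{array}{ll}
\fl u+u=v^p &\mbox{ in } \R^n,\\
\fl v+v=u^q &\mbox{ in } \R^n,
\end{array}\right.
\label{sys}
\ee
where $n\geq1$ and $0<\alpha\leq2$. For $\alpha=2$ the operator is the usual Laplacian, and for $\alpha<2$,
$$\fl u(x)=C_{n,\alpha}\,PV\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+\alpha}}\,dy .$$
By a {\em positive solution} we mean a pair of positive continuous functions which tend to zero at infinity and satisfy (\ref{sys}) in the sense of distributions.

For $\alpha=2$, the existence of positive solutions below the critical hyperbola is due to de Figueiredo and Yang \cite{FY}, Sirakov \cite{Si}, and Bonheure, Moreira dos Santos and Ramos \cite{BSR}. Radial symmetry for $p,q>1$ was obtained in \cite{FY} and by Busca and Sirakov \cite{BS}. So far as we know, uniqueness and nondegeneracy have remained open, even for least energy solutions, apart from cases that reduce to a single equation; see \cite{BSR} and the survey \cite{BST} for background. The main such case is $p=q$, where $u=v$. It is covered by \cite{Kw} if $\alpha=2$. If $\alpha<2$, the uniqueness of ground states of the single equation is due to Frank, Lenzmann and Silvestre \cite{FL,FLS}, and all positive solutions on the line are treated in \cite{FW} (for $p=2$) and in \cite{JZZ}. Our concern is the case $p\neq q$.

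The radial form of (\ref{sys}) with $\alpha=2$ has two shooting parameters. Without the linear terms, scaling removes one of them, and this gives uniqueness for the Lane--Emden system \cite{Da,HV}. Scaling is also the basis of the recent work of Lu \cite{Lu} on the critical Hardy--Littlewood--Sobolev system, which uses total positivity and the alternating Euler--Lagrange iteration. However, system (\ref{sys}) has no scaling invariance. Chen and Wang \cite{CW} recently proved uniqueness for a different system without scaling, namely $-\Delta v+v=vw$, $-\Delta w+aw=v^2/2$. They use complete monotonicity in $|x|^2$ and a cumulative inequality for Gaussian mixtures. Complete monotonicity is not preserved by general real powers. We work instead with logarithmic convexity in $|x|^2$, which is.

To see where the difficulty lies, take two radial solutions, and suppose for the moment that $u_1/u_2$ and $v_1/v_2$ are decreasing. Every solution satisfies the Pohozaev identities
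\be
\int(\kappa v^p-u)\,v=\int(\kappa u^q-v)\,u=0,
\label{poh}
\ee
where
$$\kappa=1-\frac{n\gamma}{\alpha},\qquad \gamma=1-\frac1{p+1}-\frac1{q+1}.$$
Since the operator is symmetric, we also have
\be
\int(\kappa v_1^p-u_1)\,v_2=\int(\kappa u_2^q-v_2)\,u_1 .
\label{cross}
\ee
If $\kappa v_1^p-u_1$ and $\kappa u_2^q-v_2$ changed sign only once, from plus to minus, then by (\ref{poh}) the two sides of (\ref{cross}) would have opposite signs. For $p=q$ this sign property is evident, because $v^p/u=u^{p-1}$. For $p\neq q$ it is not, and there is also no evident reason for two solutions to be ordered.

We get around both obstacles by placing an arbitrary solution between two explicit barriers. One step uses a Hopf type lemma analogous to that of Li and Chen \cite{LC}. When an anti-symmetric function is folded onto a half space, the kernel is replaced by the difference between itself and its mirror image. This difference is positive and vanishes exactly to first order on the plane, so that any region where the function is positive forces a nonzero normal derivative. For the Green function, this gives $u''(0)<0$, which is what the upper barrier requires. We prove the following

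\begin{mthm} (Uniqueness)

Assume that $p,q>0$ and $pq>1$. If $\alpha<2$, assume also that $p,q\geq1$. Then (\ref{sys}) has a positive solution if and only if
\be
\frac1{p+1}+\frac1{q+1}>1-\frac{\alpha}{n}.
\label{sub}
\ee
In that case the positive solution is unique up to translation. Both components are radially symmetric and strictly decreasing about a common point $x^o$, and $\log u$, $\log v$ are convex functions of $|x-x^o|^2$.
\label{t1}
\end{mthm}

\begin{mthm} (Nondegeneracy)

Let $(u,v)$ be the solution in Theorem \ref{t1}. Then every bounded solution of
\be
\fl\phi+\phi=pv^{p-1}\psi,\qquad \fl\psi+\psi=qu^{q-1}\phi\quad\mbox{ in }\R^n
\label{lin}
\ee
is a linear combination of $(\partial_iu,\partial_iv)$, $i=1,\dots,n$.
\label{t2}
\end{mthm}

\begin{rem}
For $\alpha=2$, the theorems cover the whole superlinear range, including exponents below $1$. For $\alpha<2$, the case $\min\{p,q\}<1$ is not settled here, since the order used in Section \ref{s3} is not preserved by powers less than $1$.
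\end{rem}

\begin{rem}
Under (\ref{sub}), nontrivial nonnegative solutions with $u\in L^{q+1}$ and $v\in L^{p+1}$ are positive solutions in our sense; see Step 2 of the proof of Proposition \ref{iter}. Hence the theorems apply to finite energy solutions as well.
\end{rem}
\bigskip

{\bf Outline of the Proof.}

1) Every positive solution is radial, and $u''(0)<0$ (Section \ref{s2}).

2) The map $f\mapsto G*(G*f^q)^p$, where $G$ is the Green function, preserves an order that compares the concentration of two radial functions (Section \ref{s3}).

3) It also preserves a class $\cS$ of functions that are log-convex in $|x|^2$. The solutions obtained by iteration in $\cS$ satisfy an integrated form of the sign property above (Section \ref{s4}).

4) By 1), every solution lies between two members of $\cS$, and hence between two solutions as in 3). These coincide by (\ref{cross}) (Section \ref{s5}).

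5) A linear version of the argument gives nondegeneracy (Section \ref{s6}).

\section{A Hopf type lemma and radial symmetry}\label{s2}

From now on, $p,q$ satisfy the assumptions of Theorem \ref{t1}, and we may suppose that $p\geq q$. Put $q_0=\min\{q,1\}$, so that $p>1$ and $pq_0>1$. We write $f(r)$ for the value of a radial function on $|x|=r$, and $f\asymp g$ if $f/g$ lies between two positive constants.

Let $G_m$ be the kernel of $(m-\Delta)^{-1}$, and $G$ that of $(\fl+1)^{-1}$. Then $G=G_1$ if $\alpha=2$, while for $\alpha<2$ Kato's formula \cite{Ka} reads
\be
G=\frac{\sin(\pi\alpha/2)}{\pi}\int_0^\infty
\frac{m^{\alpha/2}\,G_m}{m^\alpha+2m^{\alpha/2}\cos(\pi\alpha/2)+1}\,dm .
\label{kato}
\ee
We use the following standard facts; for $\alpha<2$ see \cite[Appendix C]{FLS}.

(G1) $G$ is an average of heat kernels. In particular $G$ is positive and radial, $\int G=1$, and $G'(r)<0$ for $r>0$.

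(G2) Convolution with $G$ maps $L^a$ boundedly into $L^b$ if $1\leq a\leq b\leq\infty$ and $1/a-1/b<\alpha/n$. For bounded $f$, the only bounded solution of $\fl w+w=f$ is $G*f$.

(G3) $G\asymp\Gamma$ on $|x|\geq1$, where
$$\Gamma(x)=(1+|x|)^{-n-\alpha}\ \mbox{ if }\alpha<2,\qquad
\Gamma(x)=(1+|x|)^{-\frac{n-1}2}e^{-|x|}\ \mbox{ if }\alpha=2 .$$

Thus (\ref{sys}) is equivalent to $u=G*v^p$, $v=G*u^q$. Moreover,
\be
G*\Gamma^\mu\leq C_\mu\,\Gamma^{\min\{\mu,1\}}\qquad\mbox{for }\mu\geq0,\ \mu\neq1 .
\label{conv}
\ee
For $\alpha=2$ this follows from (G3) and $\Gamma(x-y)\Gamma(y)\leq\Gamma(x)$. For $\alpha<2$, splitting the integral at $|y|=|x|/2$ gives $G*\Gamma\leq C\Gamma$, and the case $\mu<1$ follows by Jensen's inequality.

Denote
$$T_\lambda=\{x_1=\lambda\},\quad\Sigma_\lambda=\{x_1>\lambda\},\quad
x^\lambda=(2\lambda-x_1,x_2,\dots,x_n),$$
and $u_\lambda(x)=u(x^\lambda)$. The next lemma is the integral counterpart of the one in \cite{LC}.

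\begin{lem} (A Hopf type lemma)

Let $f$ be bounded, with $f(x^\lambda)=-f(x)$, $f\geq0$ in $\Sigma_\lambda$, and $f$ not zero almost everywhere. Then $w=G*f$ is anti-symmetric, $w>0$ in $\Sigma_\lambda$, and
$$\liminf_{\delta\searrow0}\frac{w(x^o+\delta e_1)}{\delta}>0\qquad\mbox{for every }x^o\in T_\lambda .$$
\label{hopf}
\end{lem}

{\bf Proof.} For any bounded anti-symmetric $f$,
\be
G*f(x)=\int_{\Sigma_\lambda}\big[G(x-y)-G(x-y^\lambda)\big]f(y)\,dy .
\label{fold}
\ee
For $x,y\in\Sigma_\lambda$ the bracket is positive and at most $G(x-y)$. Hence $w>0$ in $\Sigma_\lambda$. By Fatou's lemma, the lower limit is at least
$$\int_{\Sigma_\lambda}2(y_1-\lambda)\frac{|G'(|x^o-y|)|}{|x^o-y|}\,f(y)\,dy>0 .$$
\qed

Applying (\ref{fold}) to $f_\lambda-f$ with $\lambda\geq0$, we also see that convolution with $G$, or with $G_m$, preserves the class of bounded radial nonincreasing functions.

\begin{lem}
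Let $(u,v)$ be a positive solution.

(a) $u\asymp\Gamma$, $v\asymp G*\Gamma^q$, and $v\leq C_\tau\Gamma^{\tau q_0}$ for each $\tau\in(0,1)$. In particular, $v^p\leq C\Gamma^\sigma$ for some $\sigma>1$, and $v^p/u\to0$ at infinity.

(b) A bounded solution of (\ref{lin}) satisfies $|\phi|\leq Cu$, $|\psi|\leq Cv$, and
$$\phi=G*(pv^{p-1}\psi),\qquad\psi=G*(qu^{q-1}\phi).$$

(c) $u$ and $v$ are smooth, $|\nabla u|\leq Cu$, and $|\nabla v|\leq Cv$.

(d) Let $N(x,y)=G(x-y)/(u(x)v(y))$. For each $\eta>0$ we can write $N=N_1+N_2$, where $N_1,N_2\geq0$, $N_1$ is bounded, and
$$\int N_2(x,y)\,v^{p+1}(y)\,dy\leq\eta\qquad\mbox{for all }x .$$
\label{est}
\end{lem}

{\bf Proof.} (a) By Jensen's inequality if $q<1$, and by the boundedness of $u$ if $q\geq1$, we have $v\leq C(G*u)^{q_0}$. Since $pq_0>1$ and $G*u\to0$ at infinity, for every $\epsilon>0$ we have $v^p\leq\epsilon\,G*u$ outside some ball. Hence
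$$u\leq\epsilon\,G*G*u+C_\epsilon\Gamma^\tau .$$
By (\ref{conv}), we can fix $\epsilon<1$ with $\epsilon\,G*G*\Gamma^\tau\leq\frac12\Gamma^\tau$. Iterating the inequality gives $u\leq2C_\epsilon\Gamma^\tau$, and so $v\leq C\Gamma^{\tau q_0}$. Take $\tau$ with $\sigma=\tau pq_0>1$. Then $u=G*v^p\leq C\Gamma$ by (\ref{conv}). Also $u\geq c\,G*1_{B_1}\geq c\,\Gamma$. Finally, $v=G*u^q\asymp G*\Gamma^q$.

(b) By (a) and $pq_0>1$, there is $d>0$ such that
$$u^{q-1}\leq C\Gamma^{q_0-1},\qquad v^{p-1}\leq C\Gamma^{1-q_0+2d}.$$
The first integral equation holds by (G2). Suppose that $|\psi|\leq C\Gamma^\mu$, which is true for $\mu=0$. If $\mu+1-q_0+2d>1$, then (\ref{conv}) gives $|\phi|\leq C\Gamma$. Otherwise it gives $|\phi|\leq C\Gamma^{\mu+1-q_0+d}$. Then $u^{q-1}|\phi|\leq C\Gamma^{\mu+d}$ with $\mu+d<1$, and so $|\psi|\leq C\Gamma^{\mu+d}$ by (G2) and (\ref{conv}). After finitely many steps we reach $|\phi|\leq C\Gamma\leq Cu$. Then the second integral equation holds, and $|\psi|\leq CG*u^q=Cv$.

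(c) We use the interior estimates for bounded $w$ (see \cite{Sil} for $\alpha<2$): if $\fl w$ is bounded, then $w\in C^\beta$ for $\beta<\alpha$; if it is $C^\beta$ in a ball, then $w$ is $C^{\beta+\alpha}$ in any smaller concentric ball, provided that neither $\beta$ nor $\beta+\alpha$ is an integer. Since $u,v>0$, they give smoothness. The gradients are bounded. For $\alpha=2$ this is because $\nabla G\in L^1$. For $\alpha<2$ the functions $t^p,t^q$ are Lipschitz on bounded sets, so the estimates are uniform in $\R^n$ up to the first derivatives. Now apply (b) to $(\partial_iu,\partial_iv)$.

(d) By (a) and (\ref{conv}),
$$\int_{|y|>R}N(x,y)v^{p+1}(y)\,dy\leq C\,\Gamma(R)^{\frac{\sigma-1}2}\,
\frac{G*\Gamma^{\frac{\sigma+1}2}(x)}{u(x)}\leq C\,\Gamma(R)^{\frac{\sigma-1}2}.$$
Fix $R$ so that this is at most $\eta/2$. The region $|y|\leq R$, $|x-y|<\delta$ contributes at most $C_R\int_{B_\delta}G$, which is at most $\eta/2$ for small $\delta$. On the remaining set, $N$ is bounded by (G3) and (a). \qed

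We now use the method of moving planes in the integral form of Chen, Li and Ou \cite{CLO}. To allow $q<1$, we estimate the relative difference $(u-u_\lambda)/u$.

\begin{pro}
After a translation, every positive solution is radial, with
\be
u'(r)<0,\quad v'(r)<0\quad\mbox{for }r>0,\qquad u''(0)<0 .
\label{strict}
\ee
\label{sym}
\end{pro}

{\bf Proof.} Let $\bar q=\max\{q,1\}$, and
$$m=\sup_{\Sigma_\lambda}\frac{(u-u_\lambda)_+}{u}\in[0,1],\qquad
\Sigma_\lambda^-=\{x\in\Sigma_\lambda\mid v_\lambda(x)<v(x)\}.$$
In $\Sigma_\lambda$ we have $u^q-u_\lambda^q\leq\bar qm\,u^q$, and hence $v-v_\lambda\leq\bar qm\,v$ by (\ref{fold}). Therefore $v^p-v_\lambda^p\leq p\bar qm\,v^p1_{\Sigma_\lambda^-}$ there. By (\ref{fold}) again and Lemma \ref{est}(d),
$$m\leq p\bar qm\Big(\eta+C_\eta\int_{\Sigma_\lambda^-}v^{p+1}\Big).$$
Choosing $\eta$ small, we find $\delta_0>0$, independent of $\lambda$, such that
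\be
\int_{\Sigma_\lambda^-}v^{p+1}<\delta_0\quad\mbox{ implies }\quad
u_\lambda\geq u,\ \ v_\lambda\geq v\ \mbox{ in }\Sigma_\lambda .
\label{small}
\ee

The hypothesis of (\ref{small}) holds for all large $\lambda$. Let $\lambda_o$ be the infimum of those $\mu$ for which its conclusion holds for every $\lambda\geq\mu$. It is finite, because $u$ is positive and tends to zero. If $u_{\lambda_o}\not\equiv u$, then $v_{\lambda_o}>v$ in $\Sigma_{\lambda_o}$ by Lemma \ref{hopf}. By dominated convergence, the hypothesis of (\ref{small}) then holds for all $\lambda$ near $\lambda_o$, against the choice of $\lambda_o$. So $u$ and $v$ are symmetric about $T_{\lambda_o}$ and nonincreasing in $x_1$ on $\Sigma_{\lambda_o}$.

Now apply Lemma \ref{hopf} to
$$-\partial_1u=G*(-\partial_1v^p),\qquad-\partial_1v=G*(-\partial_1u^q).$$
We obtain $\partial_1u<0$ and $\partial_1v<0$ in $\Sigma_{\lambda_o}$, and $\partial_{11}u<0$ on $T_{\lambda_o}$. In particular, $T_{\lambda_o}$ contains every maximum point of $u$. Since the $x_1$ direction is arbitrary, the proposition follows. \qed

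We call such a solution {\em centered}. Write $f_{[t]}(x)=f(tx)$ and $Df=x\cdot\nabla f$. If $f$ is bounded and $g=G*f$, then $\fl g_{[t]}=t^\alpha(f_{[t]}-g_{[t]})$, that is,
\be
g_{[t]}=t^\alpha\,G*f_{[t]}-(t^\alpha-1)\,G*g_{[t]} .
\label{dil}
\ee

\begin{lem}
A centered solution satisfies
\be
Du=G*\big(D(v^p)+\alpha(v^p-u)\big),\qquad Dv=G*\big(D(u^q)+\alpha(u^q-v)\big),
\label{Du}
\ee
and the identities (\ref{poh}). In particular, (\ref{sub}) is necessary for existence.
\label{pohl}
\end{lem}

{\bf Proof.} By Lemma \ref{est}, the functions $u,v,u^q,v^p$ are integrable, and $D(u^q)$, $D(v^p)$ are bounded. So we may differentiate (\ref{dil}) at $t=1$, which gives (\ref{Du}). Let
$$I=\int u^q\,G*v^p=\int u^{q+1}=\int v^{p+1}.$$
Multiplying the first equation in (\ref{Du}) by $u^q$ and integrating, we get
$$-\frac{n}{q+1}I=-\frac{np}{p+1}I+\alpha I-\alpha\int uv .$$
Thus $\int uv=\kappa I$, which is (\ref{poh}). It forces $\kappa>0$, which is (\ref{sub}). \qed

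In the rest of the paper we assume (\ref{sub}). Together with $pq>1$, it says that $0<\gamma<\alpha/n$.

\section{An order among radial functions}\label{s3}

Let $\cD$ be the set of positive, continuous, radial, nonincreasing functions that tend to zero at infinity. For radial $f$, put
$$M_f(r)=\int_0^rf(t)\,t^{n-1}dt .$$
Let $g\in\cD$, and let $f$ be radial and continuous. We write $f\preceq g$ if $f/g$ is bounded and
$$\left\{\begin{array}{ll}
f/g\mbox{ is nonincreasing,}&\mbox{when }\alpha=2,\\
M_f/M_g\mbox{ is nonincreasing,}&\mbox{when }\alpha<2.
\end{array}\right.$$
For probability densities, these are the likelihood ratio order and the reversed hazard rate order \cite{SS}. By differentiation, the monotonicity of $M_f/M_g$ is equivalent to
\be
\frac{f(r)}{g(r)}\leq\frac{M_f(r)}{M_g(r)}\qquad\mbox{for all }r>0 .
\label{rh}
\ee
So it follows from the monotonicity of $f/g$. For $f\geq0$, either condition gives $f/g\leq f(0)/g(0)$, and boundedness is automatic. The relation is unchanged if $f$ or $g$ is multiplied by a positive constant, or if a multiple of $g$ is added to $f$. It is transitive on $\cD$, and $f\preceq g\preceq f$ only if $f$ and $g$ are proportional.

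We record two formulas. Let $f\preceq g$, and let $F$ be radial with $Fg\in L^1$ and $\int Fg=0$. If $\alpha=2$, then
\be
M_{Ff}(\infty)=\int_0^\infty M_{Fg}\;d(-f/g).
\label{dual1}
\ee
If $\alpha<2$ and $H=M_f/M_g$, then
\be
M_{Ff}(\infty)=\int_0^\infty J\,(-H')\,dR,\qquad J(R)=M_{Fg}(R)-F(R)M_g(R).
\label{dual2}
\ee
Both come from an integration by parts; for the second, first write $fr^{n-1}=H'M_g+Hgr^{n-1}$. There are no boundary terms, because $f/g$ and $H$ are bounded and $M_{Fg}$ vanishes at $0$ and at $\infty$.

\begin{lem}
Let $f\preceq g$ and $s\in\{p,q\}$. Then $g^{s-1}f\preceq g^s$, and if $f>0$, also $f^s\preceq g^s$. Moreover, $\chi f\preceq\chi g$ for every $\chi\in\cD$.
\label{pow}
\end{lem}

{\bf Proof.} This is clear for $\alpha=2$. Let $\alpha<2$, so that $s\geq1$, and put $h=f/g$. By (\ref{rh}),
$$M_f(t)\geq H(r)M_g(t)\geq h(r)M_g(t)\qquad\mbox{for }t\leq r .$$
If $\chi$ is positive and nonincreasing, then $\chi1_{B_r}$ is a superposition of the functions $1_{B_t}$, $t\leq r$, with nonnegative weights. Hence $M_{\chi f}(r)\geq h(r)M_{\chi g}(r)$, that is, $\chi f\preceq\chi g$. With $\chi=g^{s-1}$ this reads $h\leq M_{hg^s}/M_{g^s}$. If $h>0$, Jensen's inequality then gives $h^s\leq M_{h^sg^s}/M_{g^s}$. \qed

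\begin{lem}
If $f\preceq g$, then $K*f\preceq K*g$ for $K=G$ and for $K=G_m$.
\label{mono}
\end{lem}

{\bf Proof.} We know that $K*g\in\cD$, and $K*f/K*g$ is bounded.

{\em The case $\alpha=2$.} Here $K=G_m$ for some $m$. If the claim is false, there are $c\in\R$ and $r_1<r_0<r_2$ such that $w=K*(f-cg)$ satisfies
$$w(r_1)<0=w(r_0)<w(r_2).$$
Since $f/g$ is nonincreasing, the function $-\Delta w+mw=f-cg$ is either nonnegative in $B_{r_0}$ or nonpositive outside $B_{r_0}$. As $w\to0$ at infinity, both alternatives contradict the maximum principle.

{\em The case $\alpha<2$.} Let $k(r,t)=\int_{S^{n-1}}K(re_1-t\omega)\,d\omega$. Then $k(r,t)=k(t,r)$ and
$$K*f(r)=\int_0^\infty k(r,t)f(t)\,t^{n-1}dt .$$
Each $G_m$ is subharmonic away from the origin. By this and (\ref{kato}), $k(r,t)$ is nondecreasing in $t$ on $[0,r)$.

Fix $r>0$, and put
$$c=\frac{K*g(r)}{M_{K*g}(r)},\qquad F(t)=c\,(K*1_{B_r})(t)-k(r,t).$$
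Then $c\leq n/r^n$, since $K*g$ is nonincreasing. By Fubini's theorem,
$$M_{Ff}(\infty)=c\,M_{K*f}(r)-K*f(r),\qquad M_{Fg}(\infty)=0 .$$
In view of (\ref{rh}) and (\ref{dual2}), it is enough to show that $J(R)\geq0$ for $R\neq r$. The function $F$ is nonincreasing on $[0,r)$, so $J(R)\geq0$ for $R<r$. For $t>r$,
$$(K*1_{B_r})(t)=\int_0^rk(t,\tau)\,\tau^{n-1}d\tau\leq\frac{r^n}{n}\,k(t,r),$$
and so $F(t)\leq0$. Hence for $R>r$,
$$J(R)=-\int_R^\infty Fg\,t^{n-1}dt-F(R)M_g(R)\geq0 .$$
\qed

\section{An invariant class and the key inequality}\label{s4}

Let $\cS$ be the set of $f\in\cD\cap C^2(\R^n)$ with the following properties.

(S1) $|\nabla f|+|\nabla^2f|\leq Cf$ for some $C$.

(S2) $\log f$ is a convex function of $r^2$. Equivalently, $Y_f=-f'/(rf)$ is nonincreasing.

(S3) If $\alpha<2$, then $f_{[t]}\preceq f$ for all $t\geq1$. By (\ref{rh}), this is equivalent to saying that $\theta_f=r^nf/M_f$ is nonincreasing.

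For $\alpha=2$, only (S1) and (S2) are required.

\begin{lem}
If $f\in\cS$, then $f^p$, $f^q$ and $G*f$ belong to $\cS$. If $\alpha<2$, then also $f\preceq G*f$.
\label{inv}
\end{lem}

{\bf Proof.} Powers clearly preserve (S1) and (S2), and they preserve (S3) by Lemma \ref{pow}. Let $g=G*f$. It satisfies (S1), by differentiation under the integral.

{\em Step 1: $g$ satisfies (S2).} By H\"older's inequality, an average of log-convex functions is log-convex. So by (G1) it suffices to treat $e^{t\Delta}f$. Write $f(x)=\Phi_0(|x|^2)$. Then
$$e^{t\Delta}f(x)=\mathbb{E}\,\Phi_0(|x+\sqrt{2t}\,Z|^2)=:\Phi(|x|^2),$$
where $Z$ is a standard Gaussian vector. We use the additivity of squared Bessel processes \cite{SW}, which can be read off from
$$\mathbb{E}\,e^{-\xi|x+\sqrt{2t}Z|^2}=(1+4t\xi)^{-n/2}\exp\Big(-\frac{\xi|x|^2}{1+4t\xi}\Big),\qquad\xi\geq0 .$$
Namely, $|x+\sqrt{2t}Z|^2$ has the law of $X+S_{|x|^2}$, where $X=2t|Z|^2$ and $(S_a)_{a\geq0}$ is an independent compound Poisson process, with rate $1/(4t)$ and exponential jumps of mean $4t$.

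Fix $a,\delta\geq0$. The function $\Phi_1(b)=\mathbb{E}\,\Phi_0(X+S_a+b)$ is log-convex on $[0,\infty)$, and hence
$$\Phi_1(b+b')\,\Phi_1(0)\geq\Phi_1(b)\,\Phi_1(b')\qquad\mbox{for }b,b'\geq0 .$$
Take for $b,b'$ two independent copies of $S_\delta$, and take expectations. This gives $\Phi(a+2\delta)\Phi(a)\geq\Phi(a+\delta)^2$. Since $\Phi$ is continuous, it is log-convex.

{\em Step 2: if $\alpha<2$, then $f\preceq g$.} We have
$$\frac{M_{-\Delta f}}{M_f}=\frac{-r^{n-1}f'}{M_f}=Y_f\,\theta_f,$$
a product of two nonnegative nonincreasing functions. So $-\Delta f\preceq f$. By Lemma \ref{mono},
$$f-m\,G_m*f=G_m*(-\Delta f)\preceq G_m*f .$$
Thus $M_{G_m*f}/M_f$ is nondecreasing for every $m>0$. By (\ref{kato}), so is $M_g/M_f$.

{\em Step 3: if $\alpha<2$, then $g$ satisfies (S3).} Let $t\geq1$. By Step 2, $f_{[t]}\preceq g_{[t]}$, and so $G*f_{[t]}\preceq G*g_{[t]}$. By (\ref{dil}), the quotient
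$$\frac{M_{g_{[t]}}}{M_{G*f_{[t]}}}=t^\alpha-(t^\alpha-1)\frac{M_{G*g_{[t]}}}{M_{G*f_{[t]}}}$$
is therefore nonincreasing. Using (S3) for $f$ and Lemma \ref{mono}, we conclude that $g_{[t]}\preceq G*f_{[t]}\preceq G*f=g$. \qed

Next we produce solutions by the nonlinear power method, which goes back to Boyd \cite{Bo}; compare \cite{Lu}. Given $u_0\in\cD$ with $\|u_0\|_{q+1}=1$, define
\be
v_j=\frac{G*u_j^q}{a_j},\qquad u_{j+1}=\frac{G*v_j^p}{b_j},
\label{it}
\ee
where $a_j=\|G*u_j^q\|_{p+1}$ and $b_j=\|G*v_j^p\|_{q+1}$. All these functions belong to $\cD$.

\begin{pro}
There is a centered solution $(u,v)$ such that, along a subsequence,
$$u_j,\ u_{j+1}\to\frac{u}{\|u\|_{q+1}}\ \mbox{ in }L^{q+1},\qquad v_j\to\frac{v}{\|v\|_{p+1}}\ \mbox{ in }L^{p+1},$$
and also pointwise for $r>0$. Moreover,
\be
\|G*u_0^q\|_{p+1}\leq\frac{\|v\|_{p+1}}{\|u\|_{q+1}^q}.
\label{max}
\ee
\label{iter}
\end{pro}

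{\bf Proof.} {\em Step 1: convergence.} Since
$$\frac q{q+1}-\frac1{p+1}=\frac p{p+1}-\frac1{q+1}=\gamma\in\Big(0,\frac\alpha n\Big),$$
the numbers $a_j,b_j$ are bounded, by (G2). The symmetry of $G$ and H\"older's inequality give
$$a_j=b_j\int u_j^qu_{j+1}\leq b_j,\qquad b_j=a_{j+1}\int v_j^pv_{j+1}\leq a_{j+1}.$$
So $a_j$ and $b_j$ increase to a common limit $\ell\geq a_0>0$, and $\int u_j^qu_{j+1}\to1$.

By (G2) again, the $u_j$ with $j\geq1$ are bounded in $L^{s_1}\cap L^{s_2}$ for some $s_1<q+1<s_2$. Being nonincreasing, they satisfy
$$u_j(x)\leq C\min\{|x|^{-n/s_1},|x|^{-n/s_2}\}\in L^{q+1}.$$
The same argument applies to $v_j$. By Helly's theorem and dominated convergence, along a subsequence $u_j\to U$ and $u_{j+1}\to\tilde U$ in $L^{q+1}$, and $v_j\to V$ in $L^{p+1}$. The limits have norm one and $\int U^q\tilde U=1$, so $U=\tilde U$ by the equality case of H\"older's inequality. Hence $\ell V=G*U^q$ and $\ell U=G*V^p$. As $pq\neq1$, suitable multiples $u,v$ of $U,V$ satisfy $u=G*v^p$ and $v=G*u^q$. Inequality (\ref{max}) is $a_0\leq\ell$.

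{\em Step 2: regularity.} Fix $0<\delta<\alpha/n-\gamma$. Suppose that $u\in L^{(q+1)/t}$ and $v\in L^{(p+1)/t}$ for some $t\in(0,1]$, and let $t'=\max\{t-\delta,0\}$. Then
$$0\leq\frac{tp}{p+1}-\frac{t'}{q+1}=t\gamma+\frac{t-t'}{q+1}<\frac\alpha n,$$
so $u\in L^{(q+1)/t'}$ by (G2). Likewise $v\in L^{(p+1)/t'}$. Starting from $t=1$, we reach $u,v\in L^\infty$ in finitely many steps. Then $u$ and $v$ are positive and uniformly continuous, and so they tend to zero. Finally, monotone functions that converge in $L^1_{loc}$ to a continuous limit converge pointwise for $r>0$. \qed

\begin{pro} (The key inequality)

Let $(u,v)$ be obtained in Proposition \ref{iter} from some $u_0\in\cS$. Then $u$ and $v$ satisfy (S2). If $\psi\preceq v$ and $\phi\preceq u$, then
\be
\int(\kappa v^p-u)\,\psi\geq0,\qquad\int(\kappa u^q-v)\,\phi\geq0 .
\label{key}
\ee
Equality holds in the first inequality only if $\psi$ is a multiple of $v$.
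\label{keyp}
\end{pro}

{\bf Proof.} By Lemma \ref{inv}, all $u_j,v_j$ are in $\cS$, and (S2) passes to the limit. Let $F=\kappa v^p-u$. By (\ref{poh}), $\int Fv=0$.

{\em The case $\alpha=2$.} By (S2) and (\ref{strict}), $Y_u$ and $Y_v$ are positive and nonincreasing. Hence
$$\Theta=\Big(\frac1{Y_u}+\frac1{Y_v}\Big)^{-1}$$
is nonincreasing, and $\Theta<Y_u$. Let
$$d\nu=-(uv)'dr=r(Y_u+Y_v)\,uv\,dr,$$
so that $u'v'r^{n-1}dr=\Theta\,r^nd\nu$. Since $v^p-u=-\Delta u$, integration by parts gives, for $R>0$,
\begin{eqnarray*}
M_{v^{p+1}}(R)-M_{uv}(R)&=&\int_0^R\Theta\,r^nd\nu+Y_u(R)\,R^n\int_R^\infty d\nu\\
&>&\int_0^\infty\Theta\,\min\{r,R\}^nd\nu,
\end{eqnarray*}
and
$$nM_{uv}(R)=\int_0^\infty\min\{r,R\}^nd\nu .$$
Apply Chebyshev's inequality to the nonincreasing functions $\Theta$ and $\min\{1,R/r\}^n$, with the finite measure $r^nd\nu$. It yields
$$\frac{M_{v^{p+1}}(R)-M_{uv}(R)}{nM_{uv}(R)}>\frac{\int_0^\infty\Theta\,r^nd\nu}{\int_0^\infty r^nd\nu}
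=\frac{\int v^{p+1}-\int uv}{n\int uv}=\frac{1-\kappa}{n\kappa}.$$
In other words, $M_{Fv}(R)>0$ for every $R>0$. By (\ref{dual1}) with $g=v$ and $f=\psi$, we obtain the first inequality and its equality case. The second one follows by exchanging the two equations.

{\em The case $\alpha<2$.} By Lemma \ref{inv}, $v_j^p\preceq u_{j+1}$ and $u_j^q\preceq v_j$. In the limit, $v^p\preceq u$ and $u^q\preceq v$. Thus $F\preceq u$, and $Fv\preceq uv$ by Lemma \ref{pow}. So the function $B=M_{Fv}/M_{uv}$ is nonincreasing, and $F\leq Bu$ by (\ref{rh}). Also $B\geq0$, since $B(\infty)=0$. Consequently
$$J(R)=M_{Fv}(R)-F(R)M_v(R)\geq B(R)\big[M_{uv}(R)-u(R)M_v(R)\big]\geq0 .$$
Now (\ref{dual2}) gives the first inequality, and the second is proved in the same way.

By Lemma \ref{est}(a), $F<0$ for large $r$. Hence $B(R)>0$ for large $R$, and therefore for all $R$. The bracket above is positive by (\ref{strict}). So $J>0$, and equality in the first inequality forces $M_\psi/M_v$ to be constant. \qed

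\section{Uniqueness}\label{s5}

Fix $\beta$ with $n/(q+1)<\beta<n$. For $L,\epsilon>0$, let
$$w^-(r)=e^{-L\sqrt{1+r^2}},\qquad w^+(r)=(1+\epsilon r^2)^{-\beta/2}.$$
Both functions are in $L^{q+1}$ and satisfy (S1) and (S2). Write $E_f=-rf'/f$. Since $E_{w^\pm}$ is increasing, the quotient $w^\pm_{[t]}/w^\pm$ is nonincreasing for $t\geq1$. Hence $w^\pm\in\cS$.

\begin{lem}
Let $(u,v)$ be a centered solution. Then $w^-\preceq u\preceq w^+$ for all large $L$ and all small $\epsilon$.
\label{bar}
\end{lem}

{\bf Proof.} By Lemma \ref{est}(c) and $u'(0)=0$, we have $-u'/u\leq Lr/\sqrt{1+r^2}$ for large $L$. Then $w^-/u$ is nonincreasing.

For the upper barrier, note that
\be
E_{w^+}\leq\beta\min\{1,\epsilon r^2\}.
\label{Ew}
\ee
On the other hand, by the Hopf type inequalities (\ref{strict}), for every $R$ there is $c_R>0$ with
\be
E_u(r)\geq c_R\,r^2\qquad\mbox{for }0\leq r\leq R .
\label{Eu}
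\ee

Let $\alpha=2$. The positive function $y=-u'/u$ satisfies
$$y'=y^2-\frac{n-1}{r}\,y+\frac{v^p}{u}-1\leq y^2-\frac12$$
for large $r$. If $y\leq1/2$ at one such $r$, then $y'\leq-1/4$ from there on, and $y$ cannot stay positive. So $E_u=ry\geq\beta$ for large $r$. Together with (\ref{Ew}) and (\ref{Eu}), this gives $E_u\geq E_{w^+}$ everywhere when $\epsilon$ is small. That is, $u/w^+$ is nonincreasing.

Let $\alpha<2$. By (\ref{rh}), we need $\theta_u\leq\theta_{w^+}$. An integration by parts shows that $n-\theta_f=M_{fE_f}/M_f$. So (\ref{Ew}) gives $n-\theta_{w^+}\leq\beta\min\{1,\epsilon r^2\}$, and (\ref{Eu}) gives $n-\theta_u\geq c_R'r^2$ on $(0,R]$, with $c_R'>0$. Since $u\asymp\Gamma$, we have $\theta_u\to0$ at infinity, and so $n-\theta_u\geq\beta$ for large $r$. The claim follows for small $\epsilon$. \qed

{\bf Proof of Theorem \ref{t1}.} The necessity of (\ref{sub}) is in Lemma \ref{pohl}, existence in Proposition \ref{iter}, and symmetry in Proposition \ref{sym}.

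Take two centered solutions, and fix $L,\epsilon$ so that Lemma \ref{bar} holds for both. Let $(u^\pm,v^\pm)$ be the solutions given by Proposition \ref{iter} with $u_0=w^\pm/\|w^\pm\|_{q+1}$. Let $(u,v)$ be either of the two given solutions. By Lemmas \ref{pow} and \ref{mono}, every step of (\ref{it}) preserves the order relative to $(u,v)$. In the limit,
\be
u^-\preceq u\preceq u^+,\qquad v^-\preceq v\preceq v^+ .
\label{trap}
\ee

By Lemma \ref{est}(a), $v^+/v^-$ is bounded, so $v^-\preceq v^+$ implies $-v^+\preceq v^-$. Apply the first inequality of (\ref{key}) to $(u^-,v^-)$ with $\psi=-v^+$, and the second to $(u^+,v^+)$ with $\phi=u^-$. We get
$$\int\big(\kappa(v^-)^p-u^-\big)v^+\leq0\leq\int\big(\kappa(u^+)^q-v^+\big)u^- .$$
The two integrals are equal, because
$$\int(v^-)^pv^+=\int(v^-)^p\,G*(u^+)^q=\int u^-(u^+)^q .$$
Hence both vanish, and Proposition \ref{keyp} shows that $v^+$ is a multiple of $v^-$. By (\ref{trap}), $v=cv^-$ for some $c>0$. The system then gives $u=c^pu^-$ and $v=c^{pq}v^-$, so $c=1$.

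Thus both given solutions equal $(u^-,v^-)$. The logarithmic convexity is contained in Proposition \ref{keyp}. \qed

\section{Nondegeneracy}\label{s6}

{\bf Proof of Theorem \ref{t2}.} Let $(u,v)$ be the centered solution. Put $\cH=L^2(u^{q+1}dx)$, $\cH'=L^2(v^{p+1}dx)$, and
$$P_1h=\frac{G*(u^qh)}{v},\qquad P_2h=\frac{G*(v^ph)}{u}=\int N(\cdot,y)\,h(y)\,v^{p+1}(y)\,dy .$$
We have $P_11=P_21=1$. By the Cauchy--Schwarz inequality, $P_1:\cH\to\cH'$ and $P_2:\cH'\to\cH$ are contractions, and they are adjoint to each other. So $P=pq\,P_2P_1$ is a bounded, nonnegative, self-adjoint operator on $\cH$, with $P1=pq$.

By Lemma \ref{est}(b), the bounded solutions of (\ref{lin}) are exactly the pairs
$$(\phi,\psi)=(uh,\ qvP_1h),\qquad h\mbox{ bounded},\quad Ph=h .$$
Such an $h$ is continuous, and it is orthogonal to $1$, since $pq\neq1$. The functions $\partial_iu/u$ are of this kind. We must show that $h=0$ if it is orthogonal to all of them.

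{\em Step 1: $h$ is radial.} As in \cite{FW}, we look at anti-symmetric parts. Let $\tilde h(x)=h(x)-h(-x_1,x_2,\dots,x_n)$ and $\zeta=-\partial_1u/u$. Both are anti-symmetric about $T_0$ and fixed by $P$. They are orthogonal, and $\zeta>0$ in $\Sigma_0$. So if $\tilde h\not\equiv0$, it changes sign in $\Sigma_0$.

In that case, let $\hat h$ be the anti-symmetric function equal to $|\tilde h|$ in $\Sigma_0$. By Lemma \ref{hopf}, applied twice, $P(\hat h\pm\tilde h)>0$ in $\Sigma_0$. This means $P\hat h>\hat h$ in $\Sigma_0$, which contradicts $\langle P\hat h,\zeta\rangle=\langle\hat h,\zeta\rangle$. Hence $\tilde h\equiv0$. The direction is arbitrary, so $h$ is radial.

{\em Step 2: $P\leq1$ on the space $\cH_0$ of radial functions orthogonal to $1$.} Let $k\in\cH_0$ be smooth, and constant outside a ball. Such functions are dense in $\cH_0$. By (\ref{Eu}), $f=u(1+tk)^{1/q}$ belongs to $\cD$ for small $|t|$. By (\ref{max}) and Theorem \ref{t1}, the quotient $\|G*f^q\|_{p+1}/\|f\|_{q+1}^q$ is largest at $t=0$. Now $G*f^q=v(1+tP_1k)$ and $\int v^{p+1}P_1k=0$. So, with $I=\int u^{q+1}$, the logarithm of the quotient equals
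$$\mbox{const}+\frac{t^2}{2I}\Big(p\,\|P_1k\|_{\cH'}^2-\frac1q\,\|k\|_{\cH}^2\Big)+O(t^3).$$
Therefore $\langle Pk,k\rangle=pq\,\|P_1k\|^2_{\cH'}\leq\|k\|_{\cH}^2$.

{\em Step 3: an ordered eigenfunction.} Suppose that $h\neq0$. A radial function in $C_c^1$ is a difference of two bounded, continuous, nonincreasing ones. Hence, after subtracting a constant, we find a bounded, continuous, nonincreasing $k\in\cH_0$ with $\langle k,h\rangle\neq0$. The space $\cH_0$ is invariant under $P$, and $0\leq P\leq1$ on it. By the spectral theorem, $P^jk$ converges in $\cH$ to some $h_*\in\cH_0$ with $Ph_*=h_*$. Also $h_*\neq0$, since $\langle h_*,h\rangle=\langle k,h\rangle$.

We check that $h_*$ is bounded. Write $P_2=Q_1+Q_2$ according to Lemma \ref{est}(d). Then $Q_1$ maps $\cH'$ into $L^\infty$. The norm of $Q_2$ is at most $\eta$ on $L^\infty$, and at most $\sqrt\eta$ from $\cH'$ to $\cH$, by the Cauchy--Schwarz inequality. For small $\eta$,
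$$h_*=\sum_{j\geq0}(pq\,Q_2P_1)^j\,(pq\,Q_1P_1h_*),$$
and the series converges in $L^\infty$. So $h_*$ is bounded, and hence continuous.

By Lemmas \ref{pow} and \ref{mono}, $uP^jk\preceq u$ for all $j$. The monotonicity passes to the limit, so that $\phi=uh_*\preceq u$. By the same lemmas, $\psi=qvP_1h_*\preceq v$. The pair $(\phi,\psi)$ solves (\ref{lin}), and since $h_*\in\cH_0$,
\be
\int u^q\phi=\int v^p\psi=0 .
\label{orth}
\ee

{\em Step 4: the contradiction.} Multiply the two equations in (\ref{Du}) by $qu^{q-1}\phi$ and $pv^{p-1}\psi$ respectively, and integrate:
\begin{eqnarray*}
\int\phi\,D(u^q)&=&\int\psi\,D(v^p)+\alpha\int(v^p-u)\,\psi,\\
\int\psi\,D(v^p)&=&\int\phi\,D(u^q)+\alpha\int(u^q-v)\,\phi .
\end{eqnarray*}
Adding these and using (\ref{orth}), we arrive at
$$\int(\kappa v^p-u)\,\psi+\int(\kappa u^q-v)\,\phi=0 .$$
By uniqueness, Proposition \ref{keyp} applies to $(u,v)$. So both terms vanish, and $\psi$ is a multiple of $v$. Then $\psi=0$ by (\ref{orth}), and $\phi=G*(pv^{p-1}\psi)=0$. This contradicts $h_*\neq0$. Therefore $h=0$. \qed

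\end{document}
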